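\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\cl}[1]{\overline{#1}}

\begin{document}

\title{Stable Curves and the Onset of Chaos for Dissipative Disc Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37E30; Secondary 37D25, 37B40}

\begin{abstract}
Given an area-contracting $C^r$ embedding of the disc, $r>1$, we show that the stable branches of a typical point of an ergodic measure always reach the boundary, unless they are saddle connections.
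Thus the map is mildly dissipative exactly when it has no saddle connection.
In particular, every real H\'enon map with Jacobian of modulus less than $1$ is mildly dissipative; this was known for modulus less than $1/4$.
We deduce that, for every area-contracting embedding, the support of each invariant measure lies in the closure of the periodic points.
By a theorem of Crovisier, Pujals and Tresser, we also obtain a Sharkovskii theorem for the whole dissipative H\'enon family: the entropy vanishes exactly when the periods consist of a finite set and finitely many doubling cascades, and there is at least one cascade on the boundary of chaos.
\end{abstract}

\maketitle

%**********************************************************************

\section{Introduction}

Let $f$ be a smooth embedding of a closed disc $D$ into its interior which contracts area.
All orbits approach the \emph{attractor} $K=\bigcap_n f^n(D)$, a continuum of area zero.
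A periodic point which is not a hyperbolic sink has a stable curve, and by Pesin theory so does almost every point of a non-atomic ergodic measure.
The point divides this curve into two \emph{branches}.
If both branches reach $\partial D$, the curve cuts the disc in the way that a point cuts an interval.

Such cuts are the main means of comparing surface dynamics with dynamics in one dimension.
Collins \cite{Col99} made the stable segments of a finite piece of a homoclinic tangle into cross-cuts by opening the surface along the unstable curves.
Collapsing the cross-cuts gave a graph map, and hence periodic orbits and lower bounds for entropy.
Crovisier and Pujals \cite{CP18} studied the maps, now called \emph{mildly dissipative}, for which almost all stable curves already cut the disc, and proved a closing lemma for them.
Crovisier, Pujals and Tresser \cite{CPT24} then described the mildly dissipative maps of zero entropy.
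In this class they proved Tresser's conjecture of 1983, that area-contracting maps reach positive entropy through period-doubling cascades.

The difficulty is to tell whether a given map is mildly dissipative.
For the H\'enon family $(x,y)\mapsto(r-x^2+cy,x)$, the proof in \cite{CP18} uses Wiman's theorem on entire functions and needs $|c|<\frac14$.
This leaves out H\'enon's own value $c=0.3$, as well as the value $c=-\frac45$ studied in \cite{Col99}.

In this paper we settle the question for every area-contracting map of class $C^r$, $r>1$.
We show that for a non-atomic ergodic measure almost every stable branch leaves the disc, and that a stable branch of a periodic point either leaves the disc or is an unstable branch of another periodic point (Theorem~\ref{thm:main}).
Saddle connections are therefore the only obstruction to mild dissipation.
No perturbation is made, and the Jacobian may be arbitrarily close to $1$.

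There are two main consequences.
The first is a closing lemma with no further hypothesis: the support of any invariant measure lies in the closure of the periodic points (Theorem~\ref{thm:closing}).
This was known for hyperbolic measures \cite{Kat80} and for mildly dissipative maps \cite{CP18}.
For polynomial maps there is a related theorem of Dujardin \cite{Duj17}, whose periodic points need not be real.
The second is that the theory of \cite{CPT24} applies to every map without saddle connections, and to every H\'enon map with $0<|c|<1$ (Corollary~\ref{cor:periods} and Theorem~\ref{thm:henon}).
We do not determine the possible periods for maps which have a saddle connection.

The main case is that of a measure with a zero Lyapunov exponent.
Here nearby stable curves are joined by short arcs whose backward images stay in $D$ for a very long time.
A loop made from such arcs and pieces of $K$ encloses very little area.
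This keeps the closures of different branches in $K$ apart, and an exhaustion argument then shows that such branches cannot exist.
The periodic case is deduced from the non-atomic one using rotation numbers and the fixed point index.
Several ideas are borrowed.
Closing a returning branch by a short arc is Pixton's method \cite{Pix82}, and discarding unwanted fixed points by passing to a cover is Brown's \cite{Bro77}.
The passage from cross-cuts to periodic points follows \cite{CP18}, and the absence of connections between hyperbolic saddles of entire maps is due to Ushiki \cite{Ush80}.

Section~\ref{sec:background} collects the known results which we use.
Section~\ref{sec:trapped} contains the proofs of the main theorem and its consequences.
In Section~\ref{sec:examples} we show that saddle connections do occur, and return to the quadratic H\'enon family.

%**********************************************************************

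\section{Stable Manifolds and Plane Homeomorphisms}
\label{sec:background}

Here we fix our terminology and quote the results we need.
All measures are probability measures, and $Q(\eta)$ denotes the square $[-\eta,\eta]^2$.

\subsection{Dissipative Maps}

\begin{definition}[Dissipative maps]
Let $D$ be the closed unit disc.
A \emph{dissipative map} is a $C^r$ embedding $f:D\to\inte D$, $r>1$, such that $b=\max|\det Df|<1$.
Its \emph{attractor} is $K=\bigcap_{n\ge0}f^n(D)$.
\end{definition}

Since $D\setminus\inte f(D)$ is an annulus, we can extend $f$ to a homeomorphism of $\R^2$ under which every forward orbit enters $D$.
Then $K$ is the set of points with bounded backward orbit.
It has area zero.

An ergodic measure which is not carried by a hyperbolic sink has Lyapunov exponents $\lambda^-<0\le\lambda^+$, with $e^{\lambda^-}\le b$.
The following is standard Pesin theory \cite{BP07}.
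The charts in (2) are Lyapunov charts in which the local stable manifold has been straightened.

\begin{theorem}[Stable manifolds]
\label{thm:pesin}
Let $\mu$ be ergodic and not carried by a hyperbolic sink.
For almost every $x$, the set $W^s(x)$ of points whose orbits approach that of $x$ exponentially is an injectively immersed line, of class $C^1$ inside $D$.
It depends measurably on $x$, and the lengths of the forward images of each of its compact arcs tend to zero.
\begin{enumerate}
\item If $\lambda^+>0$, the same holds for $f^{-1}$, giving a curve $W^u(x)\subset K$ transverse to $W^s(x)$ at $x$.
\item If $\lambda^+=0$, then for each small $\epsilon>0$ there are numbers $\rho(x)\in(0,1]$ and $C^1$ charts $\Psi_x:Q(2\rho(x))\to D$, measurable in $x$, with $\Psi_x(0)=x$ and
$$e^{-\epsilon}\le\rho(fx)/\rho(x)\le e^\epsilon,\qquad \|D\Psi_x\|\le1,\qquad\|D\Psi_x^{-1}\|\le1/\rho(x).$$
The map $f_x=\Psi_{fx}^{-1}f\Psi_x$ is defined on $Q(\rho(x))$, preserves the vertical axis, and has derivative within $\epsilon$ of a matrix $\mathrm{diag}(\pm1,\pm e^{\lambda^-})$.
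The curve $W^s(x)$ is the increasing union of the arcs $f^{-n}\Psi_{f^nx}(\{0\}\times[-\rho(f^nx),\rho(f^nx)])$.
\end{enumerate}
\end{theorem}

By Poincar\'e recurrence, a non-negative measurable function which tends to zero along almost every orbit of a measure-preserving system vanishes almost everywhere.
Suppose $\mu$ is non-atomic.
Applying this to distances, we find that $W^s(x)\cap W^s(y)=\emptyset$ for almost every pair $(x,y)$, and likewise for $W^u$.
Also, for almost every $x$ the curve $W^s(x)$ is disjoint from its own iterates and from the stable curves of periodic points.

A \emph{vertical graph} is a curve $u=\phi(v)$, and a \emph{horizontal graph} a curve $v=\phi(u)$, where $\phi$ has Lipschitz constant at most $\frac1{10}$.
By splitting into countably many pieces, we see that every set of positive measure has a subset of positive measure with \emph{common coordinates}.
These are affine coordinates $(u,v)$ and a number $\eta>0$ such that, for each $x$ in the subset, an arc of $W^s(x)$ through $x$ is a vertical graph $\phi_x$ over $[-\eta,\eta]$.
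We may assume that a measurably chosen half of $W^s(x)$ points upwards, and, if $\lambda^+>0$, that $W^u(x)$ gives a horizontal graph over $[-\eta,\eta]$.
Taking the origin in the support, we may also shrink the subset into $Q(\eta')$, where $\eta'$ is as small as we please, without changing $\eta$.

\begin{definition}[Branches]
A \emph{branch} $\Gamma$ of $x$ is one of the two closed half-lines of $W^s(x)$ starting at $x$.
We write $\Gamma[y,z]$ for its arc between $y$ and $z$.
Its \emph{limit set} is $\Lambda(\Gamma)=\bigcap_{y\in\Gamma}\cl{\Gamma\setminus\Gamma[x,y]}$.
The branch is \emph{trapped} if $\Gamma\subset K$; in this case $\Lambda(\Gamma)$ is a continuum and $\cl\Gamma=\Gamma\cup\Lambda(\Gamma)$.

A \emph{saddle connection} is a branch $\Gamma$ of a periodic point $p$ which converges to a point $q$.
\end{definition}

A saddle connection is trapped, $q$ is periodic, and $\Gamma\setminus\{p\}$ is an unstable branch of $q$.
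We allow $p$ and $q$ to have an eigenvalue of modulus $1$.

\begin{definition}[Mild dissipation]
A dissipative map is \emph{mildly dissipative} if, for each ergodic measure not carried by a hyperbolic sink, almost every point has no trapped branch.
\end{definition}

The set of branches contained in $D$ is forward invariant, and hence invariant up to measure zero.
So almost every branch contained in $D$ is trapped.
For a mildly dissipative map, therefore, both branches of almost every $x$ leave $D$, and the component of $W^s(x)\cap D$ through $x$ separates $D$.
This is the form of the hypothesis used in \cite{CPT24}.

\subsection{Fixed Points and Rotation Numbers}

We use the reduction principle to describe a map near a fixed point.

\begin{theorem}[\cite{PT77}]
\label{thm:reduction}
Near a fixed point with eigenvalues $0<\lambda_2<1\le\lambda_1$, there are topological coordinates in which $f(u,v)=(\varphi(u),v/2)$, with $\varphi$ increasing, and in which the local stable curve is $\{u=0\}$.
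\end{theorem}

The next two results belong to Brouwer theory.

\begin{theorem}[Brouwer; see {\cite[Proposition 1.3]{Fra88}}]
\label{thm:brouwer}
If all fixed points of an orientation-preserving homeomorphism of $\R^2$ are isolated and of negative index, then every non-wandering point is fixed.
\end{theorem}

\begin{theorem}[Le Calvez \cite{LC05}]
\label{thm:lecalvez}
Let $h$ be a homeomorphism of the open annulus, isotopic to the identity, with a fixed point free lift $G$ to the universal cover.
Then the annulus has a non-singular oriented topological foliation whose lift has the following properties.
Each leaf is disjoint from its image under $G$, and each point $z$ is joined to $G(z)$ by a positively transverse path.
\end{theorem}

An \emph{essential annular continuum} is a continuum in the interior of a closed annulus whose complement has exactly two components, one containing each boundary circle.
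Koropecki extended a theorem of Handel to these sets.

\begin{theorem}[{\cite{Kor17}}]
\label{thm:koropecki}
Let $X$ be an essential annular continuum, invariant under a homeomorphism of the annulus isotopic to the identity, and fix a lift.
Then the set of rotation numbers of points of $X$ is closed.
Each of its elements is the rotation number of almost every point for some ergodic measure on $X$.
\end{theorem}

\subsection{Zero Entropy}

A \emph{cascade} is a set of the form $\{m2^j:j\ge0\}$, where $m\ge1$.
A map is \emph{infinitely renormalisable} if it has a nested sequence of discs $D_i$, and there are $k_i\to\infty$, such that $f^{k_i}(D_i)\subset D_i$ and $f^j(D_i)\cap D_i=\emptyset$ for $0<j<k_i$.
Such a map has infinitely many periods.

\begin{theorem}[Crovisier, Pujals and Tresser \cite{CPT24}]
\label{thm:cpt}
Let $f$ be mildly dissipative with zero topological entropy.
Then its set of periods is the union of a finite set and finitely many cascades.
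If $f$ is also a $C^1$ limit of dissipative maps of positive entropy, then it is infinitely renormalisable.
\end{theorem}

%**********************************************************************

\section{Trapped Branches}
\label{sec:trapped}

We can now state the main result.

\begin{theorem}
\label{thm:main}
Let $f$ be a dissipative map.
\begin{enumerate}
\item For every non-atomic ergodic measure, almost every point has no trapped branch.
\item Every trapped branch of a periodic point is a saddle connection.
\end{enumerate}
Hence $f$ is mildly dissipative if and only if it has no saddle connection.
\end{theorem}

Part (1) is proved in Section~\ref{sec:families}, and part (2) in Section~\ref{sec:periodic}.

\subsection{Loops and Area}

Area contraction enters through the following lemma.

\begin{lemma}
\label{lem:area}\mbox{}
\begin{enumerate}
\item No compact subset of $K$ separates the plane, and the intersection of two continua in $K$ is connected.
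\item Let $B$ be the interior of an embedded rectangle, and let $\alpha\subset B$ be its vertical midline.
Suppose $Z\subset f^n(D)$ is compact, $Z\cap B=\alpha$, and $Z\setminus\alpha$ is connected.
Then one of the two halves of $B\setminus\alpha$ has area at most $\pi b^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $f^n(D)$ is a closed disc of area at most $\pi b^n$.
It contains the bounded complementary components of each of its compact subsets.
This gives the first statement of (1).
The second follows from Janiszewski's theorem that two continua with disconnected intersection separate the plane.

In (2), suppose both halves lie in the unbounded component of $\R^2\setminus Z$.
Then there is a simple closed curve which crosses $\alpha$ once and does not otherwise meet $Z$.
It separates the endpoints of $\alpha$, although these lie in the connected set $Z\setminus\alpha$.
So one half lies in a bounded component, and hence in $f^n(D)$.
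\end{proof}

The case of a hyperbolic measure is now elementary.

\begin{lemma}
\label{lem:hyperbolic}
If $\mu$ is ergodic and non-atomic and $\lambda^+>0$, then almost every point has no trapped branch.
\end{lemma}

\begin{proof}
Otherwise, take common coordinates for a set of points near the origin whose upward branches are trapped.
Choose four of these points with pairwise disjoint stable curves and pairwise disjoint unstable curves, and order them by the heights of their horizontal graphs.
The trapped branches of the lowest two cross the horizontal graphs of the highest two.
This gives a simple closed curve in $K$, contradicting Lemma~\ref{lem:area}.
\end{proof}

\subsection{Measures with a Zero Exponent}

Let $\mu$ be ergodic and non-atomic with $\lambda^+=0$.
Put $\beta=b^{1/4}$.
Choose $\epsilon$ in Theorem~\ref{thm:pesin} so small that $b+\epsilon<\beta$, $\beta+\epsilon<1$ and $e^{6\epsilon}\beta<1$, and that $Df_x$ preserves the cone of slopes at most $\frac1{20}$.
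If $(u',v')=f_x(u,v)$, then
\begin{equation}
\label{eq:chart}
(1-\epsilon)|u|\le|u'|\le e^\epsilon|u|,\qquad |v'|\le\beta|v|+\epsilon|u|.
\end{equation}

There need not be an unstable curve through $x$, but there is a substitute in each disc $f^m(D)$.

\begin{lemma}
\label{lem:horizontal}
For almost every $x$ and every $m$, the set $f^m(D)$ contains an arc through $x$ which, in the chart $\Psi_x$, is a graph of slope at most $\frac1{20}$ over $|u|\le\rho(x)e^{-4\epsilon m}$.
\end{lemma}

\begin{proof}
Take the segment $v=0$, $|u|\le\rho(x)e^{-2\epsilon m}$ in the chart at $f^{-m}(x)$.
Its first $m$ images pass through the origin and have slope at most $\frac1{20}$.
By \eqref{eq:chart} they satisfy $|u|\le\rho(x)e^{-\epsilon m}$, and so they stay in the charts.
The last image extends at least $(1-\epsilon)^m\rho(x)e^{-2\epsilon m}$ to each side.
\end{proof}

We next show that a trapped branch does not return to its starting point.

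\begin{lemma}
\label{lem:noreturn}
For almost every $x$, every trapped branch $\Gamma$ of $x$ satisfies $x\notin\Lambda(\Gamma)$.
\end{lemma}

\begin{proof}
Write $\Psi_n$ and $\rho_n$ for the chart and radius at $f^n(x)$.
Orient the charts so that $f^n(\Gamma)$ starts along the upper half of the axis.
Call $y\in\Gamma$ \emph{$n$-close} if $f^n(y)=\Psi_n(u,v)$ with $0<|u|\le\beta^n$ and $|v|\le\rho_n$.
We claim that there is an $n_0$ such that, if $n\ge n_0$ and $y$ is $n$-close, then $\Gamma[x,y]$ contains a $2n$-close point.

Let $\gamma$ be the path which, in the chart $\Psi_n$, runs from $(u,v)$ horizontally to the axis and then along the axis to the origin.
By \eqref{eq:chart} and induction on $k\le n$, the path $f^k(\gamma)$ lies in the part of the chart $\Psi_{n+k}$ where
$$|u|\le e^{\epsilon k}\beta^n,\qquad |v|\le\beta^k\rho_n+e^{\epsilon k}\beta^n.$$
For large $n$ the induction stays in $Q(\rho_{n+k})$, because $\beta^k\rho_n\le(\beta e^\epsilon)^k\rho_{n+k}$ and $e^{\epsilon k}\beta^n/\rho_{n+k}\le(e^{3\epsilon}\beta)^n/\rho_0$.
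The same estimates show that $f^n(\gamma)$ lies in $|v|<\rho_{2n}/2$, and so misses
$$B=\Psi_{2n}\{|u|<\beta^{2n},\ \rho_{2n}/2<v<\rho_{2n}\}.$$
The point $f^{2n}(y)$ is off the axis, so $f^{2n}(\Gamma[x,y])$ contains the whole midline $\alpha$ of $B$.

Consider the loop $Z=f^{2n}(\Gamma[x,y])\cup f^n(\gamma)$, which lies in $f^n(D)$.
If $\Gamma[x,y]$ has no $2n$-close point, then $Z\cap B=\alpha$, and $Z\setminus\alpha$ is connected.
Each half of $B$ has area at least $\frac12\rho_{2n}^3\beta^{2n}$, so Lemma~\ref{lem:area} gives
$$\tfrac12\rho_0^3e^{-6\epsilon n}\beta^{2n}\le\pi\beta^{4n}.$$
This is false for large $n$, which proves the claim.

Now suppose $x\in\Lambda(\Gamma)$.
Since $W^s(x)$ is injectively immersed, a point $y$ far along $\Gamma$ and sufficiently near $x$ is $n_0$-close.
By the claim, the fixed arc $\Gamma[x,y]$ contains a $2^jn_0$-close point for every $j$.
But $f^n(\Gamma[x,y])$ lies in the axis of $\Psi_n$ for all large $n$, a contradiction.
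\end{proof}

\subsection{Families of Continua}
\label{sec:families}

The closures of the trapped branches are continua which are permuted by $f$.
We shall need to pass repeatedly to smaller continua, so we allow a general parameter space.

\begin{definition}[Families]
A \emph{family} $Y$ consists of an ergodic invertible measure-preserving map $T$ of a standard probability space $\Omega$, and continua $Y_\omega\subset K$, measurable in $\omega$, such that $Y_{T\omega}=f(Y_\omega)$.
It is \emph{trivial} if almost every $Y_\omega$ is a point.

A \emph{subfamily} of $Y$ is a family $Y'$ over an ergodic extension $\Omega'\to\Omega$ such that $Y'_{\omega'}\subset Y_\omega$ whenever $\omega'$ lies over $\omega$.
A \emph{point of $Y$} is a trivial subfamily.
\end{definition}

Every family has a point.
Indeed, by the Krylov--Bogolyubov theorem for random compact sets \cite{Cra02}, the set $\{(\omega,z):z\in Y_\omega\}$ carries a $T\times f$-invariant measure lying over that of $\Omega$, and we take an ergodic component.
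The distribution of a point of $Y$ is an ergodic measure for $f$.

\begin{definition}[Isolated families]
An arc or point $\gamma\subset D$ is \emph{shrinking} if the diameter of $f^n(\gamma)$ tends to zero.
A family is \emph{isolated} if there is a set $\Omega_0$ of positive measure such that, for almost every pair $(\omega,\omega')\in\Omega_0^2$, no shrinking arc or point meets both $Y_\omega$ and $Y_{\omega'}$.
\end{definition}

A subfamily of an isolated family is isolated, since we can pull back $\Omega_0$.

\begin{lemma}
\label{lem:isolated}
If Theorem~\ref{thm:main}(1) fails, then there is a non-trivial isolated family.
\end{lemma}

\begin{proof}
Suppose it fails for $\mu$.
By Lemma~\ref{lem:hyperbolic}, $\lambda^+=0$.
The pairs $(x,\Gamma)$, where $\Gamma$ is a trapped branch of $x$, form an extension of $\mu$ which is at most two-to-one.
Let $\Omega$ be an ergodic component, and put $Y_{(x,\Gamma)}=\cl\Gamma$.

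Choose $\Omega_0$ with common coordinates whose linear part is close to $D\Psi_x(0)$ for all of its points.
By Lemmas~\ref{lem:noreturn} and~\ref{lem:horizontal}, we can choose $\eta$ and $m_0$ so that the following hold on $\Omega_0$.
\begin{enumerate}
\item[(a)] $\cl\Gamma\cap Q(\eta)$ is the part $\tau_x$ of the graph $\phi_x$ on and above $x$.
\item[(b)] For $m\ge m_0$, the set $f^m(D)$ contains a horizontal graph $\sigma_m(x)$ through $x=(u_x,v_x)$ over $|u-u_x|\le\beta^m$.
\end{enumerate}
Finally, shrink $\Omega_0$ so that $x\in Q(\eta')$, where $\eta'$ is very small in terms of $\eta$, $m_0$, $\beta$ and the coordinates.
Distances below are measured in these coordinates.

For almost every pair $(x,\Gamma),(y,\Gamma')$ in $\Omega_0$, the graphs $\phi_x$ and $\phi_y$ are disjoint.
By recurrence for $T\times T$, there is a $d>0$ such that the pair returns to $\Omega_0^2$ infinitely often with graphs at distance at least $d$.
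Suppose a shrinking arc $\gamma$ meets both $\cl\Gamma$ and $\cl{\Gamma'}$.
Replace the pair and the arc by their images at a late return.
We may then assume that $\gamma$ has diameter less than $d$, and that $\gamma\subset f^m(D)$ for all $m$ with $\beta^m\ge d$.

Label the points so that $v_y\ge v_x$, and put $\delta=|u_y-\phi_x(v_y)|$.
Then $d\le\delta\le3\eta'$.
The arc $\gamma$ misses $Q(\eta/2)$, since otherwise it would lie in $Q(\eta)$ and join $\tau_x$ to $\tau_y$.
Choose $m$ with $\beta^{m+1}<2\delta\le\beta^m$; then $m\ge m_0$.

We now join $\tau_x$ to $\tau_y$ inside $f^m(D)$.
Truncate $\sigma_m(x)$ and $\sigma_m(y)$ so that they extend $2\delta$ to each side.
The graph $\sigma_m(y)$ crosses $\phi_x$ at a height within $\delta/5$ of $v_y$.
If the crossing is on $\tau_x$, put $\sigma=\sigma_m(y)$.
If not, it is below $x$, so $v_y-v_x\le\delta/5$ and $\sigma_m(x)$ crosses $\phi_y$.
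If this second crossing is on $\tau_y$, put $\sigma=\sigma_m(x)$.
In the remaining case, $\sigma_m(x)$ is above $\sigma_m(y)$ on $\phi_x$ and below it on $\phi_y$.
The two then meet, and we let $\sigma$ be their union.
In every case $\sigma\subset f^m(D)$ is a continuum which meets $\tau_x$ and $\tau_y$ and lies in $|v-v_y|<\delta/2$.

Let
$$Z=\cl\Gamma\cup\cl{\Gamma'}\cup\sigma\cup\gamma,\qquad B=\{v_y+\delta<v<v_y+2\delta,\ |u-\phi_y(v)|<\delta/2\}.$$
Then $Z\subset f^m(D)$ and $B\subset Q(\eta/2)$.
At the heights of $B$ we have $|\phi_x-\phi_y|\ge\frac35\delta$, so $Z\cap B$ is just the midline $\alpha\subset\tau_y$.
The set $\cl{\Gamma'}\setminus\alpha$ consists of an initial arc, which meets $\sigma$, and the closure of a tail, which meets $\gamma$.
Both $\sigma$ and $\gamma$ meet $\cl\Gamma$, so $Z\setminus\alpha$ is connected.
By Lemma~\ref{lem:area},
$$\delta^2\le C\beta^{4m}\le C(2\delta/\beta)^4,$$
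where $C$ depends only on the coordinates.
This is impossible for small $\eta'$, so the family is isolated.
\end{proof}

It remains to show that isolated families are trivial.
We begin with a simple consequence of recurrence.

\begin{lemma}
\label{lem:allornothing}
Let $z$ be a point of a family $Y$, with non-atomic distribution.
Almost surely, any branch of $z$ which has a non-degenerate initial arc in $Y$ is contained in $Y$.
\end{lemma}

\begin{proof}
A branch which is not contained in $Y$ has a maximal initial arc in $Y$, and this arc is compact.
The sum of the lengths of these arcs tends to zero along orbits, and so vanishes almost surely.
\end{proof}

\begin{lemma}
\label{lem:squeeze}
Let $z$ be a point of a non-trivial isolated family $Y$.
Then the distribution of $z$ is non-atomic, and almost surely $Y$ contains a branch of $z$.
\end{lemma}

\begin{proof}
We work on the extension where $z$ is defined.
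If the distribution had an atom, it would be carried by a periodic orbit.
Then $z_\omega=z_{\omega'}$ for a positive measure of pairs in $\Omega_0^2$, contradicting isolation.

Shrink $\Omega_0$ so that the points $z_\omega$ have common coordinates and lie near the origin.
Write $\phi_\omega$ for their vertical graphs.
For almost every pair these graphs are disjoint, so the variable $\phi_\omega(0)$ has no atoms.
Also, $Y_\omega$ misses the graph $\phi_{\omega'}$, since this is a shrinking arc which meets $Y_{\omega'}$.

For each $k$, split the space of graphs into countably many sets of uniform diameter less than $1/k$.
Within each set, almost every value of $\phi_\omega(0)$ has positive measure on both sides of it.
By Fubini's theorem, for almost every $\omega\in\Omega_0$ the graph $\phi_\omega$ is a uniform limit, from the left and from the right, of graphs which miss $Y_\omega$.

A non-degenerate continuum has arbitrarily small non-degenerate subcontinua through each of its points.
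Such a subcontinuum of $Y_\omega$ through $z_\omega$ lies between the approximating graphs, and therefore lies in $\phi_\omega$.
So $Y_\omega$ contains an initial arc of a branch, and by Lemma~\ref{lem:allornothing} it contains the branch.
By ergodicity this holds almost surely.
\end{proof}

\begin{proposition}
\label{prop:trivial}
Every isolated family is trivial.
\end{proposition}

\begin{proof}
We first show that a non-trivial isolated family $Y$ has a non-trivial subfamily which is almost surely strictly smaller.
Choose a point $z$ of $Y$.
By Lemma~\ref{lem:squeeze}, after an ergodic extension which is at most two-to-one we can choose equivariantly a branch $\Gamma\subset Y$ of $z$.
This branch is trapped, so Lemmas~\ref{lem:hyperbolic} and~\ref{lem:noreturn} give $z\notin\Lambda(\Gamma)$.
Thus $\Lambda(\Gamma)$ is a strictly smaller subfamily.

Suppose it is trivial, say $\Lambda(\Gamma)=\{z'\}$.
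Then $z'$ is a point of the non-trivial isolated family $\cl\Gamma=\Gamma\cup\{z'\}$.
By Lemma~\ref{lem:squeeze}, this family contains a branch of $z'$, which must meet $\Gamma$.
The distance between $z$ and $z'$ therefore tends to zero along orbits.
Hence $z=z'$, a contradiction.

We now construct a smallest non-trivial subfamily.
For a continuum $X\subset K$ put $w(X)=-\int_D\operatorname{dist}(a,X)\,da$.
This function is bounded, continuous, and strictly increasing under inclusion.
Starting from a non-trivial isolated family $Y^1$, choose a non-trivial subfamily $Y^{i+1}$ of $Y^i$ for which the expectation $\E w(Y^{i+1})$ is within $1/i$ of the infimum over all non-trivial subfamilies of $Y^i$.
The inverse limit of the parameter spaces is ergodic, and carries the isolated family $Y^\infty=\bigcap_iY^i$.

Let $z$ be a point of $Y^\infty$.
It is also a point of each $Y^i$, so each $Y^i$ contains one of the two branches of $z$.
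As the $Y^i$ decrease, one branch lies in all of them, and $Y^\infty$ is non-trivial.
It therefore has a non-trivial subfamily $Y'$ with $\E w(Y')<\E w(Y^\infty)$.
But $Y'$ is a subfamily of every $Y^i$, so
$$\E w(Y^\infty)\le\E w(Y^{i+1})\le\E w(Y')+1/i$$
for all $i$, a contradiction.
\end{proof}

Lemma~\ref{lem:isolated} and Proposition~\ref{prop:trivial} prove Theorem~\ref{thm:main}(1).

\subsection{Cross-Cuts and Periodic Points}

We can now find many parallel stable cross-cuts.

\begin{lemma}
\label{lem:crosscuts}
Let $\mu$ be ergodic and non-atomic, and let $V$ be open with $\mu(V)>0$.
There are a closed disc $D'\subset D$ with $K\subset\inte D'$, a rectangle $R\subset V\cap D'$ which meets $\partial D'$ in its top and bottom sides, and a set $S\subset R$ of positive measure, with the following property.
Each $y\in S$ lies on an arc $\gamma_y\subset R$ of $W^s(y)$ which is a cross-cut of $D'$ from the top of $R$ to the bottom, and any two of these arcs are equal or disjoint.
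\end{lemma}

\begin{proof}
Take common coordinates for a subset of $V$, and choose a typical $x$ for which $(x,\phi_x)$ is in the support of the distribution of $(y,\phi_y)$.
Apply Theorem~\ref{thm:main}(1), and Lemma~\ref{lem:allornothing} with $Y=K$.
We find points $a^\pm\notin K$ on the graph $\phi_x$, above and below $x$, such that the arc between them lies in $V$.

For large $n$ the disc $f^n(D)$ misses $a^\pm$.
Approximate it by a polygonal disc $D'$ which still misses $a^\pm$, has edges of slope $\pm1$, and has no vertex on $\phi_x$.
The piece of $\phi_x$ in $D'$ through $x$ is a cross-cut ending transversely on two edges.
Let $R$ be a thin rectangle around it, and let $S$ consist of the typical $y$ with $(y,\phi_y)$ close to $(x,\phi_x)$.
If two of the resulting arcs meet, they are maximal arcs in $D'$ of the same injectively immersed line, and so are equal.
\end{proof}

Given these cross-cuts, the argument of Crovisier and Pujals \cite{CP18} applies whether or not $f$ has saddle connections.

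\begin{theorem}[Closing lemma]
\label{thm:closing}
For every dissipative map, the support of every invariant measure lies in the closure of the set of periodic points.
\end{theorem}

\begin{proof}
By ergodic decomposition we may assume that $\mu$ is ergodic and non-atomic.
Suppose an open set $V$ of positive measure contains no periodic point.
Apply Lemma~\ref{lem:crosscuts}, and choose an iterate $g$ of $f$ with $g(D)\subset\inte D'$.
For $y\in S$ and $k\ge1$, the arc $g^k(\gamma_y)$ is disjoint from $\gamma_y$, so it lies to the left or to the right of $\gamma_y$ in $D'$.

This side depends only on $k$.
For suppose it differs for $y$ and $y'$.
Identify $D'$ with $[-1,2]\times[0,1]$ so that $\gamma_y$ and $\gamma_{y'}$ are the vertical sides of $[0,1]^2$.
Each coordinate of $g^k-\mathrm{id}$ then has opposite signs on the corresponding pair of sides of this square.
The Poincar\'e--Miranda theorem gives a fixed point of $g^k$ in $R\subset V$.

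The first return map of $g$ to $S$ preserves measure, so it cannot move almost all the arcs $\gamma_y$ in the same direction.
Hence there are $y\in S$ and $k$ such that $g^k(y)\in S$ lies to the right of $\gamma_y$.
If the side for $jk$ is the right, then $g^{jk}(g^ky)$ lies to the right of $\gamma_{g^ky}$, and so of $\gamma_y$.
By induction, the side is the right for all multiples of $k$.
In the same way it is the left for all multiples of some $l$, which is absurd for $kl$.
\end{proof}

\subsection{Branches of Periodic Points}
\label{sec:periodic}

We need a familiar consequence of Theorem~\ref{thm:lecalvez}.

\begin{lemma}
\label{lem:free}
In the setting of Theorem~\ref{thm:lecalvez}, let $x$ and $y$ be periodic points whose rotation numbers for $G$ have opposite signs.
Then there is an essential simple closed curve $\gamma$ which separates $x$ from $y$ and satisfies $h(\gamma)\cap\gamma=\emptyset$.
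\end{lemma}

\begin{proof}
The two orbits give positively transverse loops through $x$ and $y$, with winding numbers of opposite signs.
No transverse loop is null-homotopic, since a non-singular foliation of the plane has no closed transversal.
It follows that no leaf meets both loops.
Otherwise we could slide one loop along that leaf until they met, and concatenate multiples with total winding number zero.

Choose a simple subloop of each.
These are essential and bound a compact annulus.
A half-leaf which enters this annulus through one boundary cannot leave it.
By the Poincar\'e--Bendixson theorem it accumulates on a closed leaf $\gamma$, which is essential.
Positive transversals cross $\gamma$ in one direction only, so $\gamma$ misses both of the original loops, and separates them.
Its preimage in the universal cover is a single leaf, so $h(\gamma)\cap\gamma=\emptyset$.
\end{proof}

Now let $\Gamma$ be a trapped branch of a periodic point $p$.
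Replacing $f$ by an iterate, we assume that $f$ preserves orientation and fixes $p$ and $\Gamma$.
Let $L=\cl\Gamma$.
This is an invariant continuum which does not separate the plane, so it has a basis of neighbourhoods which are discs.

\begin{lemma}
\label{lem:atomic}
Every ergodic measure on $L$ is carried by a periodic orbit.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:crosscuts} gives three disjoint parallel cross-cuts of $D'$ through typical points of $L$.
The connected set $\Gamma\subset D'$ comes arbitrarily near the outer two points, so it meets the middle cross-cut.
But that cross-cut lies in a stable curve disjoint from $W^s(p)$.
\end{proof}

A fixed point in $L$ is not a hyperbolic sink, since all points of $\Gamma$ tend to $p$.
Its eigenvalues are therefore real and of the same sign, with $|\lambda_2|<1\le|\lambda_1|$.

\begin{lemma}
\label{lem:noflip}
Every fixed point in $L$ has positive eigenvalues.
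\end{lemma}

\begin{proof}
Suppose $q\in L$ is fixed and $A=Df(q)$ has negative eigenvalues.
Then $q\ne p$.
Use polar coordinates to identify $\R^2\setminus\{q\}$ with the upper half of $\A=S^1\times\R$.
Extend $f$ to a homeomorphism $h$ of $\A$ by setting $h(e,t)=(A_te/|A_te|,t)$ on $\A^-=\{t\le0\}$, where
$$A_t=(1+t)A+tI\quad(-1\le t\le0),\qquad A_t=-I\quad(t\le-1).$$
The periodic points in $\A^-$ form a connected set $\Pi$, consisting of $\{t\le-1\}$ and four vertical segments.
This set contains the $\alpha$- and $\omega$-limit sets of all points of $\A^-$.

Let $X=(L\setminus\{q\})\cup(S^1\times\{0\})$.
Choose the lift $\tilde h$ for which $p$ has rotation number $0$.
All points of $\A^-$ have the same rotation number $\rho_0\in\frac12+\Z$.
We claim that each rational $a/n$ strictly between $0$ and $\rho_0$ is the rotation number of a point of $X$.

If not, let $G$ be $\tilde h^n$ followed by translation by $-a$.
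The projection of its fixed point set is closed and misses $X\cup\A^-$.
Let $W$ be the component of the complement of this projection which contains $X\cup\A^-$.
Let $\hat W$ be the cover of $W$ corresponding to the fundamental group of $\A^-$.
It is an open annulus, and contains a homeomorphic copy of an annular neighbourhood of $X\cup\A^-$.
The map $h^n$ preserves $W$, and has a lift $\hat h$ to $\hat W$ which agrees with $h^n$ on the copy of $X\cup\A^-$.

The map $\hat W\to\A$ is an isomorphism on fundamental groups, so $\hat h$ has a lift lying over $G$.
This lift has no fixed point, and its rotation numbers at $p$ and on $\Pi$ are $-a$ and $n\rho_0-a$.
These have opposite signs, so Lemma~\ref{lem:free} gives a curve $\gamma\subset\hat W$ separating $p$ from a point of $\Pi$.
One closed side of $\gamma$ is mapped into its interior by $\hat h$.
Thus no point of $\gamma$ is periodic, and the $\alpha$- and $\omega$-limit sets of such a point lie on opposite sides of $\gamma$.
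It follows that $\gamma$ misses $\Pi$, and then that it misses $\A^-$.

Collapse $\A^-$ back to the point $q$.
Then $\gamma$ bounds a compact disc $E$ which has $q$ in its interior and does not contain $p$.
If $\hat h(E)\subset E$, the points of $\Gamma$ near $q$ cannot tend to $p$.
If $\hat h^{-1}(E)\subset E$, the projection of $E$ to the plane consists of points with bounded backward orbits, so $K$ has non-empty interior.
Both are impossible, and the claim follows.

By changing the extension of $f$ outside $D$, we may regard $h$ as a homeomorphism of a closed annulus in which $X$ is an essential annular continuum.
Theorem~\ref{thm:koropecki} now gives an ergodic measure on $X$ with irrational rotation number.
It gives no mass to $S^1\times\{0\}$ and is not periodic, contradicting Lemma~\ref{lem:atomic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $q\in L$ be fixed, and take the coordinates of Theorem~\ref{thm:reduction}.
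Call the side $u>0$ \emph{repelling} if $\varphi(u)>u$ for all small $u>0$, and similarly for the other side.
A repelling side has no fixed points near $q$.
If the side $u>0$ is not repelling, there are arbitrarily small forward invariant sets $(0,u_0)\times(-v_0,v_0)$.
These miss $\Gamma$, since each orbit in $\Gamma$ eventually tends to $p$ along its local stable curve.
Being open, they also miss $L$.
In particular, $L$ contains only finitely many fixed points.

Modify $f$ inside these half-neighbourhoods so that every side becomes repelling.
To do so, precompose with a homeomorphism supported in their closures, equal to the identity on $u=0$ and to $(\varphi^{-1}(2u),v)$ near $q$ on the side concerned.
The resulting homeomorphism $f'$ agrees with $f$ on $L$, and each of its fixed points in $L$ is isolated and has index $-1$.

Remove from the plane the closed set of all other fixed points of $f'$, and take the universal cover of the component containing $L$.
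This is a plane containing a homeomorphic copy of $L$, and $f'$ has a lift which preserves this copy.
All fixed points of the lift lie over fixed points in $L$, so they are isolated and have index $-1$.
By Theorem~\ref{thm:brouwer}, the $\alpha$-limit set of any point of $L$ consists of fixed points.
As there are finitely many of these, it is a single point.

Take $z\in\Gamma\setminus\{p\}$, and let $q$ be the limit of its backward orbit.
After replacing $z$ by a preimage, this orbit stays in the chart at $q$.
It must then lie on the half-axis $v=0$ of a repelling side.
The arc $U$ of this half-axis from $q$ to $z$ lies in $K$.
The points $f^{-1}(z)$ and $z$ are now joined in $K$ by an arc of $\Gamma$ and by an arc of $U$.
By Lemma~\ref{lem:area} these arcs have connected intersection, so they coincide.
Taking preimages, the whole tail of $\Gamma$ beyond $z$ is $U\setminus\{q\}$.
Thus $\Gamma$ converges to $q$.
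\end{proof}

\begin{corollary}
\label{cor:periods}
Let $f$ be a dissipative map with no saddle connection.
Then $f$ has zero entropy if and only if its set of periods is the union of a finite set and finitely many cascades.
If $f$ has zero entropy and is a $C^1$ limit of dissipative maps of positive entropy, then it is infinitely renormalisable, and there is at least one cascade.
\end{corollary}

\begin{proof}
A map of positive entropy has a horseshoe \cite{Kat80}, so the odd parts of its periods are unbounded.
The rest follows from Theorems~\ref{thm:main} and~\ref{thm:cpt}.
\end{proof}

\subsection{H\'enon Maps}

\begin{definition}[Dissipative H\'enon maps]
A \emph{dissipative H\'enon map} is a map $H(x,y)=(P(x)+cy,x)$ of $\R^2$, where $P$ is a real polynomial of even degree at least $2$ and $0<|c|<1$.
We write $K_H$ for the compact set of points with bounded orbit.
Entropy and invariant measures refer to the restriction of $H$ to $K_H$.
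\end{definition}

The next lemma extends Ushiki's theorem \cite{Ush80} to allow an eigenvalue of modulus $1$.

\begin{lemma}
\label{lem:noconnection}
A dissipative H\'enon map has no saddle connection.
\end{lemma}

\begin{proof}
Suppose a branch $\Gamma$ of $p$ converges to $q$.
Let $G$ be an iterate which fixes $p$, $q$ and $\Gamma$ and has positive eigenvalues at both points.
We have $p\ne q$, since otherwise $\Gamma$ would bound an invariant region of finite area.
Regard $G$ as an automorphism of $\C^2$.
The complex strong stable curve of $p$ contains $\Gamma$, and is the image of an injective holomorphic map $\psi:\C\to\C^2$ with $\psi(0)=p$.

There is also an injective holomorphic map $\chi:\C\to\C^2$ whose image contains uncountably many points of $\Gamma$, and consists of points tending to $q$ under $G^{-1}$.
If $q$ is hyperbolic, we take its unstable curve.
Otherwise $q$ has eigenvalue $1$, and is an isolated fixed point \cite{FM89}.
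In this case the points other than $q$ whose backward orbits stay near $q$ and tend to it form finitely many petals.
Each petal is the image of a left half-plane under an injective holomorphic map conjugating $\xi\mapsto\xi+1$ to $G$ \cite{Ued91,LRT16}.
The conjugacy extends this map to $\C$, and one of the petals gives $\chi$.

The analytic set $\{(\zeta,\xi):\psi(\zeta)=\chi(\xi)\}$ is uncountable, and both projections are injective on it.
It therefore has a component of dimension one, which is the graph of an injective holomorphic function $\theta$ on a domain $U\subset\C$.
The graph is closed in $\C^2$, so $\theta$ tends to infinity at each point of $\partial U$.
Put $\theta=\infty$ off $U$.
By Rad\'o's theorem $\theta$ is then meromorphic on $\C$, and by injectivity it is a M\"obius map.
Since $p\notin\chi(\C)$, its pole is at $0$.
Hence $\psi=\chi\circ\theta$ is bounded near infinity, contradicting Liouville's theorem.
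\end{proof}

A H\'enon map need not have a trapping disc, so we collect its escaping orbits in a sink.

\begin{lemma}
\label{lem:model}
Let $H$ be a dissipative H\'enon map.
There is a smooth diffeomorphism $F$ of $\R^2$, equal to $H$ near $K_H$, which is a dissipative map of a large ellipse containing all its bounded orbits.
Every bounded orbit of $F$ either lies in $K_H$ or tends to one hyperbolic fixed sink outside $K_H$.
Locally, $F$ can be chosen to depend $C^1$ continuously on the coefficients of $H$, with the same ellipse.
\end{lemma}

\begin{proof}
Conjugating by $-\mathrm{id}$ if necessary, we assume that $P$ has negative leading coefficient.
Choose $\kappa$ with $\sqrt{|c|}<\kappa<1$, and put $\kappa'=-c/\kappa$ and $s=\kappa+\kappa'$.
The linear map $(x,y)\mapsto(sx+cy,x)$ has eigenvalues $\kappa$ and $\kappa'$, with $|\kappa'|<\kappa$, so it contracts some Euclidean norm.
For large $C$, let $\xi$ be smooth and non-decreasing, with $\xi(t)=t$ for $t\ge1-C$ and $\xi(t)=-C$ for $t\le-1-C$.
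Put
$$N(x)=\xi(P(x)-sx),\qquad F(x,y)=(sx+cy+N(x),\,x).$$
This map has Jacobian $-c$.
Since $N$ is bounded, it sends every large ball of the norm into a smaller one.

A bounded orbit $(x_n,x_{n-1})$ of $F$ satisfies
$$x_{n+1}=\sum_{k\ge0}g_kN(x_{n-k}),\qquad g_k=\frac{\kappa^{k+1}-\kappa'^{\,k+1}}{\kappa-\kappa'}>0.$$
Since $g_0=1$ and $N$ has an upper bound independent of $C$, we obtain $x_{n+1}\le N(x_n)+M$ with $M\ge0$ independent of $C$.
Choose $R$ so that $K_H\subset\{|x|<R\}$ and $P(x)-sx+M\le-2|x|$ for $|x|\ge R$.
Then choose $C$ so large that $F=H$ for $|x|\le R+1$, and that $C'=C-M-1$ exceeds both $R$ and $(C+1)/2$.

If $|x_n|<R$ for all $n$, the orbit lies in $K_H$.
If $|x_n|\ge R$, then $x_{n+1}\le\max(-2|x_n|,-C')$, so eventually the orbit stays in $x\le-C'$.
On a neighbourhood of this half-plane $N=-C$, so $F$ is an affine contraction there, and the orbit tends to its fixed point.
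All the choices can be made uniformly for nearby coefficients.
\end{proof}

\begin{theorem}
\label{thm:henon}
Let $H$ be any dissipative H\'enon map.
\begin{enumerate}
\item $H$ is mildly dissipative: for each ergodic measure not carried by a hyperbolic sink, almost every point has no branch contained in $K_H$.
\item The support of every invariant measure lies in the closure of the real periodic points.
\item $H$ has zero entropy if and only if its set of periods is the union of a finite set and finitely many cascades.
\item If $H$ has zero entropy and is a limit of H\'enon maps of the same degree with positive entropy, then its set of periods contains a cascade.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F$ be given by Lemma~\ref{lem:model}.
Apart from the extra sink, $F$ and $H$ have the same ergodic measures and periodic orbits, so they have the same entropy.
A saddle connection of $F$ consists of bounded orbits which do not tend to that sink.
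It would therefore lie in $K_H$, and be a saddle connection of $H$.
By Lemma~\ref{lem:noconnection} there is none.
Also, a branch of $H$ contained in $K_H$ is a trapped branch of $F$.
We now apply Theorems~\ref{thm:main} and~\ref{thm:closing} and Corollary~\ref{cor:periods} to $F$.
\end{proof}

%**********************************************************************

\section{Examples}
\label{sec:examples}

\begin{example}[A saddle connection]
\label{ex:connection}
The vector field
$$\dot u=u-u^3,\qquad \dot v=(\tfrac52u^2-2)v-2v^3$$
has divergence $-1-\frac12u^2-6v^2$, and points inwards on all large circles.
Its time-one map is therefore a dissipative map of a large disc.
The points $(0,0)$ and $(1,0)$ are hyperbolic saddles, and the segment between them is a saddle connection.
So the exception in Theorem~\ref{thm:main} is needed, even for real analytic maps.
\end{example}

\begin{example}[The first transition to chaos]
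Fix $c$ with $0<|c|<1$, and let $H_r(x,y)=(r-x^2+cy,x)$.
There are no bounded orbits when $r$ is very negative, and there is a horseshoe when $r$ is large \cite{DN79}.
Let $r_*(c)$ be the infimum of the parameters with positive entropy.
Positive entropy is an open condition \cite{Kat80}, so the entropy at $r_*(c)$ is zero.
By Theorem~\ref{thm:henon}, there is an $m$ such that $H_{r_*(c)}$ has orbits of all periods $m2^j$.
For $c=-\frac45$, the trellis computed in \cite{Col99} gives entropy at least $0.527$ at $r=\frac32$.
A full cascade is therefore already present at a smaller parameter, where the entropy is still zero.
\end{example}

\begin{example}[H\'enon's parameters]
The map with $r=1.4$ and $c=0.3$ is conjugate to the one studied by H\'enon.
Theorem~\ref{thm:henon} needs no information about its tangencies or Lyapunov exponents.
It shows that both branches of every periodic saddle contain points which escape in backward time, and that the support of every invariant measure is approximated by real periodic points.
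\end{example}

%**********************************************************************

\section{Further Study}

The closing lemma holds for all dissipative maps, but Corollary~\ref{cor:periods} excludes those with a saddle connection.
The connection in Example~\ref{ex:connection} consists of wandering points, apart from its ends, and can be broken without changing any invariant measure.
We have not shown that this is always so in zero entropy, but we expect the following.

\begin{conjecture}
If a dissipative map has zero entropy, then no interior point of a saddle connection is chain recurrent.
Further, Corollary~\ref{cor:periods} holds for all dissipative maps.
\end{conjecture}

Our arguments also give no estimate of how far a branch must be followed before it leaves the disc.
Such an estimate would indicate how large a trellis is needed to describe the dynamics to a given accuracy by the methods of \cite{Col99}.

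Finally, Theorem~\ref{thm:closing} concerns the supports of invariant measures.
For an interval map, every recurrent point is a limit of periodic points.
It would be interesting to know whether this also holds for dissipative H\'enon maps.

%**********************************************************************

\end{document}
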